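\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\mb}{\mathbb}
\newcommand{\mc}{\mathcal}
\newcommand{\bs}{\backslash}
\newcommand{\dv}{\operatorname{div}}

\title[Hyperbolic manifolds in round spheres]{Equivariant minimal immersions and hyperbolic manifolds in round spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every closed hyperbolic $3$-manifold has a finite cover that embeds minimally in a round sphere, and one that embeds minimally in a flat torus. After scaling, the induced metrics are arbitrarily close to the hyperbolic metric. The same holds for closed arithmetic hyperbolic manifolds of simplest type in every dimension $d\geq3$. In particular, round spheres contain closed embedded minimal submanifolds of every dimension $d\geq 3$ with arbitrarily pinched negative sectional curvature. The construction rests on a persistence theorem for equivariant minimal immersions whose estimates do not depend on the codimension.
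\end{abstract}

\maketitle

\section{Introduction}

Every closed orientable surface embeds minimally in $\mb S^3$ by Lawson \cite{La}, and every closed nonorientable surface embeds minimally in $\mb S^4$ by Karpukhin, Kusner, McGrath and Stern \cite{KKMS}. Much less is known in higher dimensions. Already the existence of a non-equatorial minimal hypersphere was Chern's spherical Bernstein problem. It was settled in many dimensions by Hsiang \cite{Hs} and Tomter \cite{To}, and recently in the remaining ones by Qin, Wang and Zhou \cite{QWZ}. Behind it lies a wider problem, whose topological part Hsiang raised for hypersurfaces (see \cite{Wa}).

\begin{question}[Realization Problem]
Which closed manifolds embed minimally in a round sphere, and what can the induced metric look like?
\end{question}

The basic difficulty is that variational methods lose control of the topology beyond dimension two. Wang, Wang and Zhou \cite{WWZ} recovered this control for hypersurfaces invariant under a group with three-dimensional orbit space. They obtained minimal embeddings of $S^3$, $T^3$ and $S^1\times S^2$ in $\mb S^4$, and T.~Wang \cite{Wa} then found infinitely many further circle bundles. A closed hyperbolic manifold has no circle action, so a reduction of this kind cannot reach the most abundant class of $3$-manifolds.

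On the geometric side, Yau \cite[Problem 101]{Yau} asked whether a sphere contains a closed minimal surface of negative curvature. Constant negative curvature is impossible by Bryant \cite{Br}. Song \cite{So} constructed minimal surfaces that are almost hyperbolic in an averaged sense. Ancona, Labourie, Roig-Sanchis and Toulisse \cite{ALRT} obtained immersed ones with almost constant negative curvature, and Caniato \cite{Ca} found embedded negatively curved ones in $\mb S^4$. Gao, Kunnawalkam Elayavalli, Manzoor and Patchell \cite{GKMP} extended the representation-theoretic input of Song's method to hyperbolic $3$-manifold groups. They suggested that almost hyperbolic minimal submanifolds should also exist in dimensions $d\geq3$.

In this paper, we construct such submanifolds and show that they are embedded. Recall that an arithmetic hyperbolic manifold is of \emph{simplest type} if it is defined by a quadratic form over a totally real field. Closed ones exist in every dimension.

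\begin{theorem}\label{thm:main}
Let $(M,g_0)$ be a closed hyperbolic $d$-manifold. Suppose that $d=3$, or that $d\geq 4$ and $M$ is arithmetic of simplest type. Then for every $\epsilon>0$ and $m\in\mb N$ there exist $N\in\mb N$, finite covers $M''\to M'\to M$, and smooth minimal embeddings
\[
M'\hookrightarrow \mb T^N=\mb R^N/\mb Z^N,\qquad M''\hookrightarrow\mb S^{2N-1},
\]
such that in each case a constant multiple of the induced metric is $\epsilon$-close to $g_0$ in $C^m$.
\end{theorem}

\begin{corollary}\label{cor:main}
For every $d\geq3$ and $\epsilon>0$, some round sphere contains a closed embedded minimal $d$-dimensional submanifold whose sectional curvatures lie in $[-(1+\epsilon)\kappa,-\kappa]$ for some $\kappa>0$. Likewise, some Euclidean space contains a properly embedded periodic one.
\end{corollary}

\begin{remark}
We make the following comments.
\begin{itemize}
\item[(1)] We know of no earlier closed minimal submanifold of a round sphere with dimension at least three and negative sectional curvature.
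\item[(2)] By geometrization, Theorem \ref{thm:main} applies to every closed aspherical $3$-manifold whose fundamental group contains no $\mb Z^2$.
\item[(3)] The passage to a finite cover is essential to our method, and we have no bound on the codimension or on $\kappa$. In particular, we do not decide whether a hyperbolic $3$-manifold embeds minimally in $\mb S^4$.
\end{itemize}
\end{remark}

\subsection{Equivariant minimal immersions}
Write $M=\Gamma\bs X$ with $X=\mb H^d$. We study maps from $X$ to Hilbert spaces that are equivariant for affine isometric actions of $\Gamma$. Their images have no continuous symmetry in general, but their equation lives on the compact manifold $M$. The terms in the next two theorems are defined in Section \ref{sec:pre}.

\begin{theorem}[Persistence]\label{thm:persist}
Let $u$ be a nondegenerate equivariant minimal immersion. Let $u_j\to u$ be equivariant maps whose representations $\rho_j$ satisfy $\inf_j\lambda(\rho_j)>0$. Then for large $j$ there are sections $\psi_j$, tending to zero in every Sobolev norm, such that $u_j+\psi_j$ is a nondegenerate minimal immersion.
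\end{theorem}

\begin{theorem}[Stability of the model]\label{thm:model}
For $d\geq 3$, the Busemann functions define an isometric minimal immersion $u_0$ of $\mb H^d$ in a Hilbert space. It is equivariant, stable and nondegenerate for every closed oriented hyperbolic manifold $\Gamma\bs\mb H^d$.
\end{theorem}

The idea of approximating a homogeneous minimal submanifold of infinite codimension through finite representations is due to Song \cite{So}. His model is the Poisson embedding in a Hilbert sphere, which was calibrated by Besson, Courtois and Gallot \cite{BCG}. Our model lies in a flat space and is approximated by cohomology classes, in the spirit of Kazhdan's theorem on Bergman metrics \cite{Rh}. It is a harmonic version of the embedding given by Crofton's formula \cite{Ro}. We do not use strong convergence of representations.

\subsection{Outline}
Section \ref{sec:pre} collects notation and the results that we quote. Theorems \ref{thm:persist} and \ref{thm:model} are proved in Sections \ref{sec:persist} and \ref{sec:model}. We then apply persistence three times. In Section \ref{sec:walls}, the model is replaced by the translates of one harmonic function attached to an equidistributed, almost geodesic hypersurface. In Section \ref{sec:tori}, this function is moved first to a tree-like cover and then to a finite cover. The covers are chosen so that its translates separate points, which gives the embedding in a torus. In Section \ref{sec:spheres}, we pass to the sphere through a small quotient of the Clifford torus.

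\section{Preliminary}\label{sec:pre}

Throughout, $d\geq3$, $X=\mb H^d$ has metric $g_0$ and base point $o$, and $G=\operatorname{Isom}^+(X)$. After passing to a double cover, we assume $\Gamma\subset G$. Fix a compact set $D\subset X$ with $\Gamma D=X$. Norms are taken with respect to $g_0$, and $W^m$ denotes the Sobolev space $W^{m,2}$.

\subsection{Equivariant maps}
Let $\rho$ be an orthogonal representation of $\Gamma$ on a real Hilbert space $\mc H$. We use the following terms:
\begin{itemize}
\item a \emph{section} is a smooth map $\psi:X\to\mc H$ with $\psi\circ\gamma=\rho(\gamma)\psi$; its Sobolev norms are computed on $M$;
\item $\lambda(\rho)=\inf\int_M|d\psi|^2/\int_M|\psi|^2$, over nonzero sections;
\item an \emph{equivariant map} is a smooth map $u:X\to\mc H$ with $\gamma^*du=\rho(\gamma)du$;
\item if $u$ is an immersion, $g_u$ is the induced metric on $M$, $A$ is the second fundamental form, and $\Pi^\perp$ is the normal projection;
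\item $L_u\psi=\Delta^\perp\psi+\sum_{a,b}\langle A_{ab},\psi\rangle A_{ab}$ is the Jacobi operator on normal sections.
\end{itemize}

\begin{definition}
An equivariant minimal immersion $u$ is \emph{nondegenerate} if no nonzero normal section satisfies $L_u\psi=0$. For equivariant maps $u_j$ into possibly different Hilbert spaces, we write $u_j\to u$ if $\sup_j\sup_X|\nabla^mdu_j|<\infty$ for every $m$, and
\[
|u_j(x)-u_j(y)|\to|u(x)-u(y)|\quad\text{locally uniformly on }X\times X.
\]
\end{definition}

If $u_j\to u$, then the squared distances converge smoothly, and so do all inner products of derivatives. Hence $g_{u_j}\to g_u$ smoothly. If $u$ is a minimal immersion, the mean curvature of $u_j$ tends to zero in every $W^m$.

Our examples arise as follows. Let $\Lambda\subset\Gamma$ be a subgroup and $\chi:\Lambda\to\{\pm1\}$ a character, omitted from the notation when trivial. A \emph{$(\Lambda,\chi)$-function} is a smooth function $\theta$ on $X$, with values in $\mb R$ or $\mb R/\mb Z$, such that $\theta\circ a=\chi(a)\theta$ for $a\in\Lambda$. Let $\rho_{\Lambda,\chi}$ be the induced representation, given by right translation on
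\[
\Big\{\xi:\Gamma\to\mb R\ :\ \xi(a\gamma)=\chi(a)\xi(\gamma)\text{ for }a\in\Lambda,\ \ \sum_{\Lambda\bs\Gamma}|\xi|^2<\infty\Big\}.
\]
Its sections are the maps $x\mapsto(\psi(\gamma x))_\gamma$, where $\psi$ is a real $(\Lambda,\chi)$-function with all norms $W^m(\Lambda\bs X)$ finite. We identify the section with $\psi$; the norms agree. In particular, $\lambda(\rho_\Lambda)$ is the bottom $\lambda_0(\Lambda\bs X)$ of the spectrum. The scalar Sobolev inequality gives
\begin{equation}\label{eq:sob}
\sum_{\Lambda\gamma\in\Lambda\bs\Gamma}\|\psi\circ\gamma\|^2_{C^1(B_1(x))}\leq C(M)\,\|\psi\|^2_{W^d(\Lambda\bs X)}\qquad\text{for all }x\in X.
\end{equation}
Thus $\psi$ tends to zero at infinity in $\Lambda\bs X$.

An $\mb R/\mb Z$-valued $(\Lambda,\chi)$-function $\theta$ has \emph{finite type} if it is the sum of a section and a function with compact support modulo $\Lambda$. It then defines the equivariant map
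\[
u_\theta(x)=\Big(\int_o^x d(\theta\circ\gamma)\Big)_{\gamma\in\Gamma}.
\]
Up to a translation, adding a section to $u_\theta$ is the same as adding it to $\theta$. If $u_\theta$ is a minimal immersion, then $\theta$ is harmonic for $g_{u_\theta}$.

\subsection{Separability}
The groups in Theorem \ref{thm:main} are virtually compact special, by Agol \cite{Ag} for $d=3$ and by Bergeron, Haglund and Wise \cite{BHW} in the arithmetic case. We use three consequences.
\begin{itemize}
\item[(G1)] $\Gamma$ embeds in some $GL_n(\mb Z)$ \cite{HW}.
\item[(G2)] Every quasiconvex subgroup has a finite-index subgroup that is a retract of a finite-index subgroup of $\Gamma$ \cite{HW}.
\item[(G3)] Quasiconvex subgroups, and products of two of them, are closed in the profinite topology of $\Gamma$ \cite{HW,Mi}.
\end{itemize}

\subsection{Almost geodesic hypersurfaces}
We also need the following fact.
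\begin{itemize}
\item[(E)] There are closed connected immersed minimal hypersurfaces $S_k$ in $M$ with $\sup|A_{S_k}|\to0$, whose normalized area measures on the bundle of tangent hyperplanes converge to the uniform measure.
\end{itemize}
For $d=3$, connected equidistributing minimal surfaces with quasi-Fuchsian constant tending to $1$ come from the construction of Kahn and Markovi\'c \cite{KM}; see \cite{LN,AA}. Their curvature tends to zero by Seppi \cite{Se}. In the arithmetic case, $M$ contains infinitely many closed immersed totally geodesic hypersurfaces, and these equidistribute by Mozes and Shah \cite{MS}.

Let $S=S_k$ with $|A_S|\leq1/2$. We recall its geometry (cf. \cite{Uh}). The group $H=\pi_1(S)$ is a quasiconvex subgroup of $\Gamma$ of infinite index, and a lift $\widetilde S\subset X$ is properly embedded. After passing to a finite cover of $S$, we assume that $S$ is two-sided and, by (G2), that $H$ is a retract of a finite-index subgroup. The signed distance $r$ to $\widetilde S$ is smooth on $X$, and $H\bs X=S\times\mb R$ has the metric
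\[
dr^2+g_S\big((\cosh r+A_S\sinh r)\,\cdot\,,(\cosh r+A_S\sinh r)\,\cdot\,\big).
\]
All derivatives of $A_S$, and hence of $dr$, are bounded uniformly in $k$. Direct computation gives
\begin{equation}\label{eq:hess}
\nabla^2\sinh r=(\sinh r)\,g_0+O(\sup|A_S|),\qquad r\,\Delta r>0\ \text{ where }r\neq0 .
\end{equation}
The metric above is uniformly bi-Lipschitz to $dr^2+\cosh^2r\,g_S$, in which $f=1/\cosh r$ satisfies $\Delta f\leq-f$. Therefore
\begin{equation}\label{eq:gapH}
\inf_k\lambda_0(H_k\bs X)>0,\qquad H_k=\pi_1(S_k).
\end{equation}
We write $T_R=\{|r|\leq R\}\subset X$, and call the translates of $\widetilde S$ \emph{walls}.

\section{Persistence of equivariant minimal immersions}\label{sec:persist}

\begin{proof}[Proof of Theorem \ref{thm:persist}]
For large $j$, the map $u_j$ is an immersion. Set $L_j=L_{u_j}$.

\medskip
{\bf Step 1.} {\it The operators $L_j$ are uniformly invertible.}

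Differentiating $\Pi^\perp\psi=\psi$ twice shows that, on normal sections, $L_j$ is the componentwise Laplacian of $g_{u_j}$ plus a first-order operator. The coefficients of the latter are bounded in every $C^m$, uniformly in $j$. Summing the scalar elliptic estimate over an orthonormal basis, we get
\begin{equation}\label{eq:ell}
\|\psi\|_{W^{m+2}}\leq C_m\big(\|L_j\psi\|_{W^m}+\|\psi\|_{L^2}\big),
\end{equation}
with $C_m$ independent of $j$. The Sobolev embedding and product inequalities also hold for Hilbert-valued maps, with constants independent of the target.

The operator $L_j$ is self-adjoint on normal sections in $L^2(g_{u_j})$. Suppose that its spectrum approaches $0$ along a subsequence. The spectral theorem gives $\psi_j$ of norm one with $L_j^q\psi_j\to0$ in $L^2$ for every $q\geq1$. By \eqref{eq:ell}, the $\psi_j$ are bounded in every $C^m$, and $L_j\psi_j\to0$ uniformly.

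Normalize $u_j(o)=0=u(o)$, and let $\mc H_\infty$ be an ultraproduct of the target spaces, with the induced action of $\Gamma$. By Taylor's formula, the sequences $u_j$ and $\psi_j$ define a smooth equivariant map $u_\infty$ and a smooth normal section $\psi_\infty$ in $\mc H_\infty$. Inner products of derivatives converge locally uniformly along the ultrafilter. Hence
\[
L_{u_\infty}\psi_\infty=0,\qquad\int_M|d\psi_\infty|^2>0,
\]
where the inequality follows from $\inf\lambda(\rho_j)>0$.

Since $u_\infty$ and $u$ have the same distance function, the closed spans of their images are equivariantly isometric. The component of $\psi_\infty$ in this span is a Jacobi section along $u$, so it vanishes. The orthogonal component is a harmonic section, so it is constant. Thus $d\psi_\infty=0$, a contradiction. Together with \eqref{eq:ell}, this bounds $L_j^{-1}:W^m\to W^{m+2}$ uniformly for large $j$.

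\medskip
{\bf Step 2.} {\it The nonlinear equation.}

Fix $m>d/2$. For a small normal section $\psi\in W^{m+2}$, let $\mc M_j(\psi)$ be the projection of the mean curvature vector of $u_j+\psi$ to the normal bundle of $u_j$. This map is built from bounded multilinear operations and the inversion of a $d\times d$ Gram matrix. So $\mc M_j:W^{m+2}\to W^m$ has uniformly bounded second derivative on a ball of fixed radius. Moreover, $\mc M_j(0)\to0$ and $D\mc M_j(0)=L_j$.

The contraction principle gives a unique small zero $\psi_j$, and $\psi_j\to0$ in $W^{m+2}$. It is smooth by elliptic regularity. By uniqueness, the convergence holds for every $m$. The mean curvature vector of $u_j+\psi_j$ is normal to this immersion and tangent to $u_j$, so it vanishes. Finally, $u_j+\psi_j\to u$, and Step 1 applied to this sequence shows nondegeneracy.
\end{proof}

We will use the theorem to move a solution from one cover to another.

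\begin{corollary}[Transplantation]\label{cor:trans}
Let $\theta$ be a $\Lambda$-function of finite type such that $u_\theta$ is a nondegenerate minimal immersion. Suppose that $(\Lambda_j,\chi_j)$ satisfy
\begin{itemize}
\item $\Lambda\subset\ker\chi_j$, and each $\gamma\notin\Lambda$ lies outside $\Lambda_j$ for large $j$;
\item $\inf_j\lambda(\rho_{\Lambda_j,\chi_j})>0$.
\end{itemize}
Then for large $j$ there are $(\Lambda_j,\chi_j)$-functions $\theta_j$ of finite type such that $u_{\theta_j}$ is a nondegenerate minimal immersion and $u_{\theta_j}\to u_\theta$. Moreover, there are $\Lambda$-invariant sets $K_j$ exhausting $X$, compact modulo $\Lambda$, such that $\theta_j-\theta\to0$ in $C^1$ uniformly on $K_j$, and $\theta_j\to0$ uniformly off $\Lambda_jK_j$.
\end{corollary}

\begin{proof}
Choose $\theta^{(i)}$ with compact support in $\Lambda\bs X$ and $\|\theta^{(i)}-\theta\|_{W^i}<1/i$. By the first hypothesis, each compact subset of $\Lambda\bs X$ embeds in $\Lambda_j\bs X$ for large $j$. Let $i(j)\to\infty$ so slowly that a compact set $\Lambda\bs K_j$ containing the $i(j)$-neighborhoods of $o$ and of the support of $\theta^{(i(j))}$ embeds.

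Extend $\theta^{(i(j))}|_{K_j}$ to a $(\Lambda_j,\chi_j)$-function $\tilde\theta_j$ vanishing off $\Lambda_jK_j$. The Sobolev norms of $d\tilde\theta_j$ and $d\theta^{(i(j))}$ agree. On any fixed compact subset of $X$, the two associated maps have the same distance function for large $j$. Hence $u_{\tilde\theta_j}\to u_\theta$. Now apply Theorem \ref{thm:persist} and \eqref{eq:sob}.
\end{proof}

\section{Stability of the Busemann immersion}\label{sec:model}

Identify $\partial X$ with the unit sphere $\mb S=\mb S^{d-1}\subset T_oX=\mb R^d$, with coordinates $\xi_1,\dots,\xi_d$ and probability measure $\sigma$. Let $\mc H_0$ be the completion of $C^\infty(\mb S)/\mb R$ in the norm
\[
\|f\|^2=d\sum_{k\geq1}a_k\int f_k^2\,d\sigma,\qquad a_k=\binom{k+d-2}{d-1},
\]
where $f_k$ is the spherical harmonic component of degree $k$. Up to a constant, this is the quadratic form of the conformally covariant operator of order $d-1$ on $\mb S$ \cite{Be}. So $G$ acts orthogonally on $\mc H_0$ by composition. The subgroup $SO(d)$ fixes no nonzero vector, and by the Howe--Moore theorem \cite{HM} neither does $\Gamma$.

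Let $b_\xi$ be the Busemann function of $\xi$ that vanishes at $o$, and define
\[
u_0(x)(\xi)=-b_\xi(x).
\]
This map is $G$-equivariant. Since $\nabla^2b_\xi=g_0-db_\xi^2$, at $o$ we have, modulo constants,
\begin{equation}\label{eq:jet}
du_0(V)=\langle V,\xi\rangle,\qquad\nabla^2u_0(V,V')=\langle V,\xi\rangle\langle V',\xi\rangle .
\end{equation}
Thus $u_0$ is isometric and harmonic, hence minimal. Its tangent space at $o$ consists of the harmonics of degree one.

\begin{lemma}\label{lem:unique}
All $G$-equivariant isometric harmonic maps from $X$ to Hilbert spaces have the same distance function, and it is unbounded.
\end{lemma}

\begin{proof}
For such a map $u$, the function $|u(x)-u(o)|^2$ is radial, vanishes at $o$, and has Laplacian $2d$. Its radial derivative at distance $s$ is therefore $2d\sinh^{1-d}s\int_0^s\sinh^{d-1}$, which tends to $2d/(d-1)$.
\end{proof}

For $\Phi=(\phi_1,\dots,\phi_d):\mb S\to\mb R^d$, define
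\[
(\mc D\Phi)_i=\sum_j(\xi_i\partial_j-\xi_j\partial_i)\phi_j .
\]
This operator is symmetric and preserves the degree of spherical harmonics.

\begin{lemma}\label{lem:eig}
On $\mb R^d$-valued harmonics of degree $k\geq1$, the eigenvalues of $\mc D$ are among $-k$, $1$ and $k+d-2$. Gradients of harmonic polynomials have eigenvalue $-k$. The eigenspace of $k+d-2$ consists of the maps
\begin{equation}\label{eq:top}
q\,\xi-\frac{|\xi|^2\nabla q}{2k+d-4},\qquad q\text{ a harmonic polynomial of degree }k-1 .
\end{equation}
\end{lemma}

\begin{proof}
Regard $\Phi$ as a homogeneous harmonic polynomial, and write $\mc D\Phi=\xi\dv\Phi-\nabla\langle\xi,\Phi\rangle+\Phi$. Substitution gives the eigenvalue $k+d-2$ for \eqref{eq:top}, the eigenvalue $-k$ for gradients, and the eigenvalue $1$ when $\dv\Phi=\langle\xi,\Phi\rangle=0$.

These three types span. Indeed, the divergence of \eqref{eq:top} is a positive multiple of $q$, so we can subtract such a map to arrange $\dv\Phi=0$. Then $\langle\xi,\Phi\rangle$ is harmonic, and we can subtract a gradient to make it vanish.
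\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:model}]
Let $\psi$ be a normal section.

\medskip
{\bf Step 1.} {\it An integral identity.}

Let $\mb B\subset\mb R^d$ be the unit ball. Consider the alternating form
\[
\omega(f_1,\dots,f_d)=\frac1{|\mb B|}\int_{\mb S}f_1\,df_2\wedge\dots\wedge df_d=\frac1{|\mb B|}\int_{\mb B}\det(\partial_jf_i),
\]
where the $f_i$ are extended harmonically. It is $G$-invariant and is well defined modulo constants. If $d-2$ arguments are smooth, it is bounded on $\mc H_0$ in the other two, because $a_k\geq k$. Hence $\omega(\psi,d\psi,du_0,\dots,du_0)$ is a smooth $(d-1)$-form on $M$, and its differential has integral zero.

We compute this differential at a point, which we move to $o$ by an element of $G$. Put $\phi_i=\partial_i\psi\in\mc H_0$ and $\Phi=(\phi_1,\dots,\phi_d)=\sum_{k\geq1}\Phi_k$. By \eqref{eq:jet} and the divergence theorem, the differential is the volume form times a positive constant times
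\[
\frac1{|\mb B|}\int_{\mb B}\Big((\dv\Phi)^2-\sum_{i,j}\partial_i\phi_j\,\partial_j\phi_i\Big)=d\sum_{k\geq1}\int\langle\Phi_k,\mc D\Phi_k\rangle\,d\sigma .
\]
The tangential part is $\Phi_1=s\xi$, where $s_{ij}=-\langle A_{ij},\psi\rangle$ is symmetric and traceless. It is the gradient of a harmonic polynomial, so the term $k=1$ equals $-|s|^2$. Thus
\[
\int_M|s|^2=\int_M d\sum_{k\geq2}\int\langle\Phi_k,\mc D\Phi_k\rangle\,d\sigma .
\]
The components of degree at least two form $\nabla^\perp\psi$. Consequently,
\begin{equation}\label{eq:Q}
-\int_M\langle L_{u_0}\psi,\psi\rangle=\int_M\big(|\nabla^\perp\psi|^2-|s|^2\big)=\int_M d\sum_{k\geq2}\int\langle\Phi_k,(a_k-\mc D)\Phi_k\rangle\,d\sigma .
\end{equation}
We have $a_2=d$. For $k\geq3$ we have $a_k>k+d-2$, since $d\geq3$. By Lemma \ref{lem:eig}, every term in \eqref{eq:Q} is nonnegative. This proves stability.

\medskip
{\bf Step 2.} {\it Nondegeneracy.}

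Suppose $L_{u_0}\psi=0$. Then at every point $\Phi_k=0$ for $k\geq3$, and $\Phi_2$ has the form \eqref{eq:top} with $q=\langle V,\xi\rangle$. By \eqref{eq:jet}, this says that $\nabla^\perp\psi=A(V,\cdot)$ for a smooth vector field $V$ on $M$. So the section $\zeta=\psi-du_0(V)$ satisfies $d\zeta=du_0\circ\mathsf B$ for a field of endomorphisms $\mathsf B$.

The normal part of the Hessian of $\zeta$ is symmetric, so $A(e_i,\mathsf Be_j)=A(e_j,\mathsf Be_i)$. In other words, the quadratic form $\xi_i\langle\mathsf Be_j,\xi\rangle-\xi_j\langle\mathsf Be_i,\xi\rangle$ is constant on $\mb S$. It vanishes where $\xi_i=\xi_j=0$, so it is zero. Hence $\mathsf B=f\,\mathrm{Id}$ for a function $f$, and $df\wedge du_0=0$ shows that $f$ is constant.

Thus $\zeta-fu_0$ is constant. Since $\zeta$ is bounded and $u_0$ is not, $f=0$. Then $\zeta$ is a $\Gamma$-fixed vector, so $\zeta=0$. Therefore $\psi$ is both tangent and normal, and it vanishes.
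\end{proof}

\section{Minimal immersions from walls}\label{sec:walls}

The main result of this section replaces $u_0$ by a map whose coordinates are circle-valued.

\begin{theorem}\label{thm:walls}
For large $k$ there is a function $\theta_k:H_k\bs X\to(0,1)$, of finite type modulo $\mb Z$, such that
\begin{itemize}
\item[(i)] $u_{\theta_k}$ is a nondegenerate minimal immersion, and constant multiples of its induced metrics converge smoothly to $g_0$;
\item[(ii)] for $\varphi_k=1-\cos2\pi\theta_k$, the functions $\varphi_k\circ\gamma$, $\gamma\in\Gamma$, separate the points of $X$, and their differentials span each cotangent space.
\end{itemize}
\end{theorem}

\begin{proof}
Let $\beta:\mb R\to(0,1)$ be the increasing bijection with $\beta'$ proportional to $\cosh^{1-d}$. Then $\beta(-t)=1-\beta(t)$. If $r_P$ is the signed distance to a hyperplane $P\subset X$, then $\beta(r_P)$ is harmonic. Set $\theta_k^0=\beta(r)$ on $H_k\bs X$, and write $|S_k|$ for the area of $S_k$.

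\medskip
{\bf Step 1.} {\it There is a constant $c>0$ with $c|S_k|^{-1/2}u_{\theta_k^0}\to u_0$.}

A wall within distance $R$ of $o$ has area bounded below in $B_{R+1}(o)$, by monotonicity. Counted over $H_k\bs\Gamma$, the walls have total area at most $C|S_k|e^{(d-1)R}$ in this ball. So at most $C|S_k|e^{(d-1)R}$ cosets satisfy $|r(\gamma o)|\leq R$. Also $|\nabla^m\theta^0_k|\leq C_me^{-(d-1)|r|}$ for $m\geq1$. Hence the maps $|S_k|^{-1/2}u_{\theta_k^0}$ have uniformly bounded derivatives. On a fixed compact set, the cosets with $|r(\gamma o)|>R$ contribute $O(e^{-(d-1)R})$ to their squared distance functions.

Let $P(\gamma)$ be the hyperplane tangent to $\gamma^{-1}\widetilde S_k$ at its closest point to $o$. For the remaining cosets, \eqref{eq:hess} shows that $r\circ\gamma$ is locally $C^1$-close to $\pm r_{P(\gamma)}$, uniformly as $k\to\infty$. By (E), the measures
\[
\mu_k=|S_k|^{-1}\sum_{H_k\bs\Gamma}\delta_{P(\gamma)}
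\]
converge vaguely to a nonzero $G$-invariant measure $\mu$ on the space of hyperplanes. Therefore
\[
|S_k|^{-1}\big|u_{\theta_k^0}(x)-u_{\theta_k^0}(y)\big|^2\to\int\big(\beta(r_P(x))-\beta(r_P(y))\big)^2d\mu(P).
\]
The integrand does not depend on the orientation of $P$. The limit is the squared distance function of the map $x\mapsto\beta(r_P(x))-\beta(r_P(o))$ into $L^2$ of the oriented hyperplanes. This map is harmonic and $G$-equivariant, and therefore homothetic. Lemma \ref{lem:unique} completes the step.

\medskip
{\bf Step 2.} {\it Proof of (i).}

By \eqref{eq:gapH} and Theorems \ref{thm:persist} and \ref{thm:model}, we obtain $\theta_k=\theta_k^0+\psi_k$ satisfying (i), with
\begin{equation}\label{eq:small}
\|\psi_k\|^2_{W^m(H_k\bs X)}=o(|S_k|)\qquad\text{for every }m .
\end{equation}
The function $\theta_k$ is harmonic for the induced metric, and tends to $0$ and $1$ at the two ends. So $0<\theta_k<1$ by the maximum principle.

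\medskip
{\bf Step 3.} {\it Proof of (ii).}

If (ii) fails along a subsequence, there are points $x_k\in D$ with one of two properties. Either some $y_k\neq x_k$ satisfies $\varphi_k(\gamma x_k)=\varphi_k(\gamma y_k)$ for all $\gamma$, or some unit vector at $x_k$ is annihilated by all $d(\varphi_k\circ\gamma)$. In the second case put $y_k=x_k$. We may assume $x_k\to x$.

Every neighborhood of a given hyperplane $P$ contains $P(\gamma)$ for at least $c'|S_k|$ cosets, where $c'>0$ depends on the neighborhood. By \eqref{eq:sob} and \eqref{eq:small}, we can thus choose $\gamma_k$ with
\[
P(\gamma_k)\to P,\qquad\|\psi_k\circ\gamma_k\|_{C^1(B_1(x)\cup B_1(y_k))}\to0 .
\]
The function $h=1-\cos2\pi\beta$ is even, satisfies $h'<0$ on $(0,\infty)$, and tends to zero at infinity. After passing to a subsequence, we get a contradiction in each of three cases.
\begin{itemize}
\item If $y_k\to y\neq x$, choose $P$ with $|r_P(x)|\neq|r_P(y)|$. Then $\varphi_k(\gamma_kx_k)$ and $\varphi_k(\gamma_ky_k)$ have different limits.
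\item If $y_k\to x$, let $V$ be the limit of the directions from $x_k$ to $y_k$, or of the annihilated vectors. Then $d(h\circ r_P)(V)=0$. This is false when $r_P(x)\neq0$ and $dr_P(V)\neq0$.
\item If $y_k\to\infty$, choose $P$ through $x$ and orthogonal to the limiting direction. Integrating \eqref{eq:hess} along the geodesic from $x_k$ to $y_k$ gives $|r(\gamma_ky_k)|\to\infty$. So $\varphi_k(\gamma_ky_k)\to0$, whereas $\varphi_k(\gamma_kx_k)\to2$.\qedhere
\end{itemize}
\end{proof}

\section{Minimal embeddings in flat tori}\label{sec:tori}

Fix a large $k$, and write $S,H,\theta,\varphi$ for $S_k,H_k,\theta_k,\varphi_k$. In this section we prove the following.

\begin{theorem}\label{thm:tori}
There are a finite-index subgroup $\Lambda\subset\Gamma$, a character $\chi$, and a $(\Lambda,\chi)$-function $\vartheta:X\to\mb R/\mb Z$ such that
\begin{itemize}
\item[(i)] $u_\vartheta$ is a nondegenerate minimal immersion, and a multiple of $g_{u_\vartheta}$ is as close to $g_{u_\theta}$ in $C^m$ as we wish;
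\item[(ii)] if $\vartheta(\gamma x)=\vartheta(\gamma y)$ for all $\gamma\in\Gamma$, then $y\in\Gamma'x$, where $\Gamma'=\bigcap_\gamma\gamma^{-1}(\ker\chi)\gamma$.
\end{itemize}
\end{theorem}

We first fix some data. By (G3), there is a finite-index subgroup $\Gamma_0\supset H$ such that $S$ embeds in $\Gamma_0\bs X$. The function $\varphi$ is positive, and $\eta(R):=\sup_{X\setminus T_R}\varphi$ tends to zero as $R\to\infty$. For each $\gamma\in\Gamma$, choose $R(\gamma)$ and a finite set $E(\gamma)\subset\Gamma$ such that
\begin{equation}\label{eq:E}
2\eta(R(\gamma))<\min_{\gamma D}\varphi,\qquad\{\gamma'\in\Gamma:\gamma'D\cap T_{R(\gamma)}\neq\emptyset\}\subset HE(\gamma).
\end{equation}

\subsection{Finite quotients}
The next lemma gives finite covers in which a bounded number of walls determines a sheet.

\begin{lemma}\label{lem:quot}
There are finite sets $\mc B,\mc C\subset\Gamma$, and finite-index normal subgroups $\Gamma_p$ of $\Gamma$ contained in $\Gamma_0$ and indexed by the primes, such that
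\begin{itemize}
\item[(a)] each $\gamma\notin H$ lies outside $H\Gamma_p$ for large $p$;
\item[(b)] for large $p$, if $\gamma g\in H\Gamma_pE(\gamma)$ for all $\gamma\in\mc B$, then $g\in\Gamma_p\mc C$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\pi:\Gamma_1\to H$ be a retraction from a finite-index subgroup, and regard $\Gamma$ as a subgroup of $GL_n(\mb Z)$ by (G1). Then $\Gamma_1$ acts on integer matrices on the right by $Y\mapsto\pi(\gamma)^{-1}Y\gamma$, and the stabilizer of the identity matrix is $H$. Inducing to $\Gamma$, we get a right $\Gamma$-module $\mc L$, free of finite rank over $\mb Z$, and a vector $v$ with stabilizer $H$. We may assume that $v\Gamma$ generates $\mc L$. Choose a finite set $\mc B_1$ such that $v\mc B_1$ generates $\mc L$.

The limit set of $H$ is a proper closed subset of $\partial X$. So there are $\gamma_1,\gamma_2$ for which the groups $J_i=\gamma_i^{-1}H\gamma_i$ have disjoint limit sets, and hence trivial intersection. A coset of $J_1$ meets a coset of $J_2$ in at most one point, so
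\[
\mc C=\{g\in\Gamma:\gamma_ig\in HE(\gamma_i)\text{ for }i=1,2\}
\]
is finite. By (G3), choose a finite-index normal subgroup $\Omega'\subset\Gamma_0$ of $\Gamma$ such that
\begin{equation}\label{eq:sep1}
\gamma\in\mc B_1,\ \ c\in\mc C,\ \ e\in E(\gamma),\ \ \gamma c\in H\Omega'e\quad\Longrightarrow\quad\gamma c\in He .
\end{equation}
There is also a finite-index normal subgroup $\Omega\subset\Omega'$ such that
\begin{equation}\label{eq:sep2}
\gamma_ig\in H\Omega E(\gamma_i)\text{ for }i=1,2\quad\Longrightarrow\quad g\in\Omega'\mc C .
\end{equation}
To see this, split $\gamma_i^{-1}HE(\gamma_i)$ into finitely many cosets of $J_i'=J_i\cap\Omega'$, and consider a pair $J_1'a$, $J_2'b$. If the two cosets meet, they meet at some $c\in\mc C$, and $\Omega J_1'a\subset\Omega'c$. If they are disjoint, then $1\notin J_1'ab^{-1}J_2'$. This set is closed by (G3), so $\Omega J_1'a\cap\Omega J_2'b=\emptyset$ once $\Omega$ is small enough.

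Let $\Gamma_p$ be the group of elements that act trivially on both $\mc L/p\mc L$ and $H\Omega\bs\Gamma$. Then $H\Gamma_p\subset H\Omega\subset\Gamma_0$. Every $\gamma\in H\Gamma_p$ satisfies $v\gamma\equiv v\pmod p$, which gives (a).

Let $\mc B_2$ be a set of representatives for $H\Omega\bs\Gamma$, and put $\mc B=\mc B_1\cup\mc B_2\cup\{\gamma_1,\gamma_2\}$. Suppose $\gamma g\in H\Gamma_pe_\gamma$ with $e_\gamma\in E(\gamma)$, for all $\gamma\in\mc B$. By \eqref{eq:sep2}, $g\in\Omega'c$ for some $c\in\mc C$. For $\gamma\in\mc B_1$, \eqref{eq:sep1} gives $\gamma c\in He_\gamma$, so
\[
v\gamma g\equiv ve_\gamma=v\gamma c\pmod p .
\]
Thus $g$ and $c$ act in the same way on $\mc L/p\mc L$.

For $\gamma\in\mc B_2$, it follows that $v\gamma c\equiv ve_\gamma\pmod p$. Only finitely many vectors are involved, so for large $p$ this congruence is an equality. Hence $H\Omega\gamma c=H\Omega e_\gamma=H\Omega\gamma g$. So $g$ and $c$ also act in the same way on $H\Omega\bs\Gamma$, and $g\in\Gamma_pc$.
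\end{proof}

\subsection{Tree-like covers}
The $\Gamma_0$-translates of $\widetilde S$ are disjoint and cut $X$ into pieces, with a dual tree $\mc T$. Let $N_p$ be the subgroup of $\Gamma_p$ generated by its vertex stabilizers. It is normal in $\Gamma_0$ and contains $H\cap\Gamma_p$. The quotient
\[
F_p=\Gamma_p/N_p=\pi_1(\Gamma_p\bs\mc T)
\]
is free of finite rank. The manifold $Y_p=N_p\bs X$ is a tree of compact pieces glued along compact walls. The group $Q_p=\Gamma_0/N_p$ acts freely on $Y_p$. It permutes the walls transitively, and the wall $Z$ given by $\widetilde S$ has the finite stabilizer $HN_p/N_p$.

\begin{lemma}\label{lem:gap}
$\liminf_{p\to\infty}\lambda_0(Y_p)>0$.
\end{lemma}

\begin{proof}
Fix a side $\tau\in\{+,-\}$ of $\widetilde S$. It contains arbitrarily large balls, so the adjacent piece has another boundary wall $c\widetilde S$, with $c\in\Gamma_0\setminus H$. We claim that $cHc^{-1}\not\subset H$. Otherwise $|r|$ attains a positive maximum on the minimal hypersurface $c\widetilde S$, which contradicts \eqref{eq:hess}.

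Choose $h\in H$ with $chc^{-1}\notin H$, and set $c_1^\tau=c$ and $c_2^\tau=ch$. For large $p$, Lemma \ref{lem:quot}(a) shows that none of $c_1^\tau$, $c_2^\tau$, $c_2^\tau(c_1^\tau)^{-1}$ lies in $HN_p$.

Choose a root piece of $Y_p$. For $g\in Q_p$, let $\tau(g)$ be the side of $Z$ that $g$ sends to the side of $gZ$ facing away from the root. Put $\iota_i(g)=gc_i^{\tau(g)}$ for $i=1,2$. Then $gZ$ is the first wall crossed on the way from $\iota_i(g)Z$ to the root.

Suppose $\iota_i(g)=\iota_j(g')$. Then $gZ=g'Z$, so $g'=gh'$ with $h'\in HN_p/N_p$, and $\tau(g')=\tau(g)=\tau$. Thus $c_i^\tau=h'c_j^\tau$ in $Q_p$, which forces $i=j$ and $h'=1$. So $\iota_1$ and $\iota_2$ are injections of $Q_p$ into itself with disjoint images.

For $f\in C_c^\infty(Y_p)$, let $\bar f(g)$ be the average of $f\circ g$ over a fixed fundamental domain of $\Gamma_0$ in $X$. The Poincar\'e inequality on a fixed large ball of $X$ gives
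\[
\|f\|_{L^2}\leq C\big(\|\bar f\|_{\ell^2}+\|df\|_{L^2}\big),\qquad\|\bar f\circ\iota_i-\bar f\|_{\ell^2}\leq C\|df\|_{L^2},
\]
with $C$ independent of $p$. Since $\sum_i\|\bar f\circ\iota_i\|^2_{\ell^2}\leq\|\bar f\|^2_{\ell^2}$, the triangle inequality gives $(\sqrt2-1)\|\bar f\|_{\ell^2}\leq C'\|df\|_{L^2}$.
\end{proof}

The manifold $Y_p$ is a finite cover of $HN_p\bs X$, so the same lower bound holds for $\lambda_0(HN_p\bs X)$. Apply Corollary \ref{cor:trans} to $\theta$ and the groups $HN_p$. We obtain $HN_p$-functions, which we denote by $\theta_{(p)}$.

Regard $\theta_{(p)}$ as a function of finite type on $Y_p$. This multiplies the associated map by a constant and includes its target in a larger Hilbert space. The map remains nondegenerate, since on the new directions the Jacobi operator is the Laplacian and $\lambda_0(Y_p)>0$.

The wall $Z$ separates $Y_p$. By the construction in Corollary \ref{cor:trans}, $\theta_{(p)}$ therefore has a real lift that tends at infinity to $0$ on one side of $Z$ and to $1$ on the other. This lift is harmonic, so its values lie in $(0,1)$. Hence, as a function to $\mb R/\mb Z$,
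\begin{equation}\label{eq:nonzero}
\theta_{(p)}\neq0\text{ everywhere},\qquad\theta_{(p)}\to0\text{ at infinity in }Y_p .
\end{equation}

\subsection{Finite covers}
Fix a large $p$. The group $F_p$ acts cocompactly on $Y_p$, and $\lambda_0(Y_p)>0$, so its rank is at least two. Identify $F_p$ with a finite-index subgroup of $SL_2(\mb Z)$. For large primes $\ell$, it surjects onto $SL_2(\mb F_\ell)$. Let $\Lambda_\ell\subset\Gamma_p$ be the preimage of $\{\pm I\}$, and let $\chi_\ell:\Lambda_\ell\to\{\pm1\}$ be the sign.

By Selberg's theorem, these quotients of $F_p$ form an expander family. Equivalently, the closed manifolds $\ker\chi_\ell\bs X$ have a uniform spectral gap \cite{Lu}. Real $(\Lambda_\ell,\chi_\ell)$-functions have mean zero on them, so $\inf_\ell\lambda(\rho_{\Lambda_\ell,\chi_\ell})>0$. Since $-I\notin F_p$, each $\gamma\notin N_p$ lies outside $\Lambda_\ell$ for large $\ell$.

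Corollary \ref{cor:trans}, applied to $\theta_{(p)}$ on $Y_p$, now gives $(\Lambda_\ell,\chi_\ell)$-functions $\theta_{p,\ell}$. They satisfy Theorem \ref{thm:tori}(i) when $p$ is large and $\ell$ is large depending on $p$. It remains to prove (ii).

\begin{claim}\label{claim:fiber}
For fixed $p$ and large $\ell$, the following holds. If $x\in X$ and $g\in\Gamma_p$ satisfy $\theta_{p,\ell}(agx)=\theta_{p,\ell}(ax)$ for all $a\in\Gamma_p$, then $g\in\ker\chi_\ell$.
\end{claim}

\begin{proof}
Suppose $(x_\ell,g_\ell)$ is a counterexample for infinitely many $\ell$. We may replace it by $(bx_\ell,bg_\ell b^{-1})$ with $b\in\Gamma_p$, and so assume $x_\ell\to x$. Then
\[
\theta_{p,\ell}(g_\ell x_\ell)=\theta_{p,\ell}(x_\ell)\to\theta_{(p)}(x)\neq0 .
\]
By \eqref{eq:nonzero} and the last assertion of Corollary \ref{cor:trans}, $g_\ell x_\ell$ lies in the $\Lambda_\ell$-orbit of a fixed compact set. Along a subsequence, $g_\ell\equiv\varepsilon b\pmod\ell$ for a fixed $b\in F_p$ and a fixed sign $\varepsilon$. In the limit,
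\[
\theta_{(p)}(abx)=\varepsilon\,\theta_{(p)}(ax)\qquad\text{for all }a\in F_p .
\]
Taking $a$ to be the powers of $b$, we see from \eqref{eq:nonzero} that $b$ has finite order. So $b=1$. As $g_\ell\notin\ker\chi_\ell$, we have $\varepsilon=-1$. Then $\theta_{(p)}(ax)=1/2$ for all $a$, which contradicts \eqref{eq:nonzero}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tori}]
Choose $\ell=\ell(p)$ so large that Claim \ref{claim:fiber} holds and the errors in the second transplantation tend to zero as $p\to\infty$. Write $\vartheta_p=\theta_{p,\ell(p)}$, $\Lambda=\Lambda_{\ell(p)}$, and $f_p=1-\cos2\pi\vartheta_p$. The function $f_p$ is $\Lambda$-invariant. For each $R$, the two transplantations give
\begin{equation}\label{eq:fp}
f_p\to\varphi\text{ in }C^1(T_R),\qquad\limsup_{p\to\infty}\ \sup_{X\setminus\Lambda T_R}f_p\leq\eta(R).
\end{equation}
Define the $\Gamma_p$-invariant function $\hat f_p=\max_{a\in\Gamma_p}f_p\circ a$. By \eqref{eq:fp}, $\hat f_p\leq\eta(R)+o(1)$ off $\Gamma_pT_R$.

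\medskip
{\bf Step 1.} {\it On each compact set $K\subset X$, we have $\hat f_p=f_p$ for large $p$.}

Choose $R$ with $K\subset T_R$ and $2\eta(R)<\min_K\varphi$. Suppose the maximum at $x\in K$ is attained at $a$. By \eqref{eq:fp}, $ax\in\Lambda T_R$ for large $p$. After multiplying $a$ by an element of $\Lambda$, we have $ax\in T_R$. By Lemma \ref{lem:quot}(a), the compact set $H\bs T_R$ embeds in $H\Gamma_p\bs X$ for large $p$. So $a\in H\cap\Gamma_p\subset N_p\subset\Lambda$, and $f_p(ax)=f_p(x)$.

\medskip
{\bf Step 2.} {\it For large $p$, if $\vartheta_p(\gamma x)=\vartheta_p(\gamma y)$ for all $\gamma$, then $y\in\Gamma_px$.}

We may assume $x\in D$. Write $y=gy'$ with $y'\in D$. We have $\hat f_p(\gamma x)=\hat f_p(\gamma y)$ for all $\gamma$. For $\gamma\in\mc B$, \eqref{eq:E} and \eqref{eq:fp} therefore force $\gamma gy'\in\Gamma_pT_{R(\gamma)}$, and so $\gamma g\in H\Gamma_pE(\gamma)$. By Lemma \ref{lem:quot}(b), $y\in\Gamma_py''$ with $y''\in\mc CD$.

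Let $K$ be a closed ball containing $D\cup\mc CD$; it does not depend on $p$. By Theorem \ref{thm:walls}(ii) and compactness, finitely many of the functions $\varphi\circ\gamma$ embed $K$ in a Euclidean space. By Step 1 and \eqref{eq:fp}, the corresponding functions $\hat f_p\circ\gamma$ also embed $K$ for large $p$. They are $\Gamma_p$-invariant, since $\Gamma_p$ is normal, so they agree at $x$ and $y''$. Hence $y''=x$.

\medskip
{\bf Step 3.} {\it Conclusion.}

Now $y=gx$ with $g\in\Gamma_p$. For each $\gamma\in\Gamma$, the point $\gamma x$ and the element $\gamma g\gamma^{-1}$ satisfy the hypothesis of Claim \ref{claim:fiber}. Thus every conjugate of $g$ lies in $\ker\chi_\ell$, that is, $g\in\Gamma'$. We take $\vartheta=\vartheta_p$.
\end{proof}

\section{Minimal embeddings in round spheres}\label{sec:spheres}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $k$ large in Theorem \ref{thm:walls}, and let $\vartheta,\Lambda,\Gamma'$ be given by Theorem \ref{thm:tori}. Let $\gamma_1,\dots,\gamma_N$ represent $\Lambda\bs\Gamma$, and put $M'=\Gamma'\bs X$. The map
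\[
\Theta=(\vartheta\circ\gamma_1,\dots,\vartheta\circ\gamma_N):M'\to\mb T^N
\]
lifts to $u_\vartheta$, up to a translation. So it is a minimal immersion with the required metric. It is injective by Theorem \ref{thm:tori}(ii). This proves the assertion for the torus.

The finite group $\mc K=\Gamma/\Gamma'$ acts on $\mb T^N$ by signed permutations, transitively on the indices, and $\Theta$ is equivariant. The $\mc K$-equivariant normal fields along $\Theta$ are the normal sections along $u_\vartheta$. Hence none of them is a nonzero Jacobi field.

Let $\mathbf 1=(1,\dots,1)\in\mb R^N$ and $U=\{w\in\mathbf 1^\perp:|w|<1\}$. For $|\delta|<1$, put $\varrho(w)=(\mathbf 1+\delta w)/|\mathbf 1+\delta w|$. On $\mb T^N\times U$, with coordinates $(t,w)$, consider the metrics
\[
h_\delta=N\sum_i\varrho_i^2\,dt_i^2+N\delta^{-2}|d\varrho|^2 .
\]
They extend smoothly across $\delta=0$, where $h_0=|dt|^2+|dw|^2$. The group $\mc K$ acts on $U$ by the underlying permutations, and preserves every $h_\delta$.

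The map $(\Theta,0)$ is a minimal embedding for $h_0$. Its Jacobi operator is the direct sum of that of $\Theta$ and the Laplacian on $\mathbf 1^\perp$-valued functions. An equivariant harmonic function of the latter kind is a constant fixed by a transitive permutation group, so it is zero. The Jacobi operator is therefore invertible on equivariant fields. By the implicit function theorem, for small $\delta$ there are $h_\delta$-minimal embeddings $\Theta_\delta:M'\to\mb T^N\times U$ that converge smoothly to $(\Theta,0)$.

Take $\delta=2\pi/n$ with $n$ a large integer. The map
\[
(\mb R/n\mb Z)^N\times U\to\mb S^{2N-1}\subset\mb C^N,\qquad(t,w)\mapsto\big(\varrho_j(w)\,e^{\sqrt{-1}\,\delta t_j}\big)_{j=1}^N,
\]
is a diffeomorphism onto an open set. It pulls the round metric back to $(\delta^2/N)h_\delta$. The preimage of $\Theta_\delta(M')$ under the finite covering $(\mb R/n\mb Z)^N\times U\to\mb T^N\times U$ is thus a closed embedded minimal submanifold of $\mb S^{2N-1}$. Let $M''$ be one of its components. It is a finite cover of $M'$, and $N/\delta^2$ times its induced metric is the lift of $\Theta_\delta^*h_\delta$. The latter converges smoothly to $g_{u_\vartheta}$ as $n\to\infty$.
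\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Apply Theorem \ref{thm:main} with $m=2$ to a closed arithmetic hyperbolic $d$-manifold of simplest type. For the Euclidean statement, take a component of the preimage of $M'$ in $\mb R^N$.
\end{proof}

\end{document}
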